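\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sL}{\mathcal{L}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\divisor}{div}

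\begin{document}

\title[Fano cyclic covers in positive characteristic]{On the birational geometry of Fano cyclic covers of arbitrary index in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in positive characteristic, every smooth tame cyclic cover of projective space with given degree and given Fano index is irrational once its dimension is large. More precisely, every Mori fiber space structure on such a cover is induced from the projective space, and the dimension of its base is bounded linearly in the index. As applications, we show that all birational automorphisms are regular, and we obtain smooth Fano varieties over $\FF_p$, of Picard number one and of any index, that are geometrically unirational but not geometrically ruled.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The method of maximal singularities of Iskovskikh and Manin \cite{IM71} shows that many complex Fano varieties of index one are birational to no other Mori fiber space, and hence are irrational. It applies to all smooth double spaces \cite{Puk89} and hypersurfaces \cite{dF13} of index one and dimension at least three, and to smooth complete intersections of index one and small codimension \cite{Zhu20}.

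When the index $r$ is larger than one, linear projections give Mori fiber spaces over bases of every dimension up to $r-1$. If the dimension is large compared with $r$, one expects all Mori fiber space structures to come from the ambient projective space (see \cite{Puk16,dF14} for such questions on hypersurfaces). Pukhlikov confirmed this for general double spaces of index two:

\begin{theorem}[\cite{Puk10}]
Let $X \to \PP^n_{\mathbb{C}}$, $n \ge 5$, be a double cover branched along a general hypersurface of degree $2n-2$. Then every rationally connected fibration of $X$ over a base of positive dimension is given by a pencil of hyperplanes, and $\Bir(X) = \Aut(X)$.
\end{theorem}

For complete intersections of higher index, Stibitz and Zhuang \cite[Appendix]{Zhu20} excluded the birational maps whose base locus has small dimension.

Less is known in positive characteristic, where neither Nadel vanishing nor the minimal model program is available. Degeneration methods prove the irrationality of many cyclic covers (see \cite{Kol95,Oka19,Sch19}), but they concern very general members and give no examples over $\overline{\FF}_p$. Koll\'ar \cite{Kol95} and Chen and Stapleton \cite{CS22} treat Fano varieties of large index in characteristic $p$ by means of differential forms. Their varieties are inseparable covers and are singular.

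Our main theorem describes the fibrations of every smooth tame cyclic cover of any given index in large dimension.

\begin{main}[see Section \ref{sec:descent}]\label{main:fib}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\delta \ge 2$ be prime to $p$. Let $X \to \PP^n_k$ be a cyclic cover of degree $\delta$ branched along a smooth hypersurface $B$, and suppose that $X$ is Fano of index $r$. Set $D \coloneqq 30\delta^2 r$, and assume one of the following.
\begin{enumerate}
\item[(a)] $n \ge (3D)^{5D^2}$.
\item[(b)] $n \ge 9D^3$, and $B$ lies in a certain dense Zariski open set of hypersurfaces (see Definition \ref{def:general}).
\end{enumerate}
Let $Y$ be a normal variety birational to $X$, and let $\phi \colon Y \to S$ be a projective surjection of relative dimension $l \ge 1$. Suppose that $K_Y \cdot L^{l-1} \le 0$ on the generic fiber for some $\phi$-ample divisor $L$. Then
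\[
    k(S) \subset k(\PP^n) \quad \text{and} \quad \dim S < 6\delta r,
\]
where both fields are viewed as subfields of $k(X)$.
\end{main}

The hypothesis on $\phi$ holds for Mori fiber spaces, and also for fibrations whose generic fiber has trivial canonical class. We do not reach the bound $\dim S \le r-1$ that one expects for Mori fiber spaces, and the bounds on $n$ are surely far from optimal. The proof needs $\delta$ to be small compared with $n$, so it does not apply to hypersurfaces in projective space.

\subsection{Applications}
Theorem \ref{main:fib} settles the rationality problem for these varieties.

\begin{main}[Theorem \ref{thm:bir}]\label{main:bir}
A variety $X$ as in Theorem \ref{main:fib} is neither ruled nor birational to a conic bundle. In particular, it is not rational. Moreover, $\Bir(X) = \Aut(X)$.
\end{main}

Since case (a) has no generality assumption, it gives explicit examples. For every $p$ and every $r$, there is a smooth Fano variety over $\FF_p$ of Picard number one and index $r$ that is unirational but not ruled over $\overline{\FF}_p$ (see Corollary \ref{cor:fermat}).

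\subsection{Outline of the proof}
Write $X$ as $y^\delta = f(x_0,\dots,x_n)$. We do not classify maximal singularities. Instead, we compare a linear system on $X$ with its Galois conjugates.

Let $C$ be a general complete intersection curve in a fiber of $\phi$. For a linear system $V$, we define its \emph{defect} $\epsilon(V)$ to be the degree of its strict transform on $C$, divided by the degree of $C$. A pencil pulled back from $S$ has defect zero, and the main task is to show that its norm to $\PP^n$ has defect zero too. The key is the following estimate, in which $A(E)$ is the log discrepancy of $E$ over $\PP^n$.

\begin{main}[Theorem \ref{thm:key}]\label{main:key}
Let $V$ be a nonzero space of forms of degree $m$ on $\PP^n$. Let $\lambda = 2^I/q$, where $I \ge 0$ and $q>m$ is a power of $p$, and suppose that $\lambda\epsilon(V) \le 8\delta^2 r$. If the norm of $s = \sum_{i<\delta} h_i y^i$ lies in $V$, then
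\[
    \delta \ord_E(h_i) \ge \ord_E(V) - \frac{2A(E)}{\lambda}
\]
for all $i$ and all prime divisors $E$ on $Y$ that are exceptional over $X$.
\end{main}

The smaller the defect, the larger $\lambda$ may be taken, and this forces the defect of the norm to vanish. This kind of self-improvement is familiar from the work of Popa and Schnell \cite{PS14}.

To prove Theorem \ref{main:key}, we approximate $V^\lambda$ by a Frobenius root \cite{BMS08}, which is generated in controlled degree. It plays the role that multiplier ideals play in \cite{dF13,Zhu20}. A version of bend and break \cite{MM86} produces many lines on which this Frobenius root has bounded degree, however large $m$ is. We then slide the valuation $\ord_E$ along these lines. This changes the order of $V$ only slightly, and it leads to a valuation that extends uniquely to $k(X)$.

\section{Preliminaries}
Throughout this article, $k$, $\delta$, $r$, $D$ and $X$ are as in Theorem \ref{main:fib}. We set $b \coloneqq 2\delta r$, so that $D = 15\delta b$. Note that $n \ge 9D^3$ in both cases (a) and (b).

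\subsection{Cyclic covers}
Let $P \coloneqq k[x_0,\dots,x_n]$, and let $f \in P$ be an equation of $B$, of degree $d = \delta a$. Then $X = \operatorname{Proj} Q$, where
\[
    Q \coloneqq P[y]/(y^\delta - f), \qquad \deg y = a.
\]
Write $\pi \colon X \to \PP^n$ for the cover, $\sigma$ for a generator of its Galois group, $H$ for the pullback of the hyperplane class, and $R$ for the smooth divisor $\{y=0\}$. We have $K_X = -rH$ with $r = n+1-(\delta-1)a$. Since $n$ is large, $a>r$, and therefore $d \ge n+2$.

The ring $Q$ is a hypersurface of dimension at least four with an isolated singularity. It is thus factorial by \cite[XI, Corollaire 3.14]{SGA2}, and $\Pic X = \mathbb{Z}H$. For $s \in Q$, set $\Nm(s) \coloneqq \prod_{j=0}^{\delta-1}\sigma^j s \in P$.

\begin{lemma}\label{lem:canonical}
Let $\mu \colon Y \to Z$ be a birational morphism of smooth varieties and let $\Delta \subset Z$ be a smooth divisor. Then every exceptional prime divisor $E$ satisfies
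\[
    \ord_E K_{Y/Z} \ge \max\{1, \ord_E \mu^*\Delta\}.
\]
\end{lemma}

\begin{proof}
At a general point of $\mu(E)$, choose local coordinates such that $z_1$ and $z_2$ vanish on $\mu(E)$, and such that $z_1$ defines $\Delta$ if $\mu(E) \subset \Delta$. The form $d\log z_1 \wedge d\log z_2$ has at most a simple pole along $E$. Hence $\ord_E K_{Y/Z} \ge \ord_E z_1 + \ord_E z_2 - 1$.
\end{proof}

\subsection{Covering families of curves}
We use the following setting.

\begin{setting}\label{set:curves}
Let $\mu \colon Y \to X$ be a birational morphism from a smooth variety, not necessarily proper, and let $\sE$ be the finite set of its exceptional prime divisors. Let $\phi \colon Y \to S$ be a dominant morphism. Let $\sC \to T$ be a smooth projective family of connected curves over a variety, with a dominant morphism $\sC \to Y$. Write $C$ for a fiber of $\sC \to T$, and assume the following.
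\begin{enumerate}
\item The strict transform of $R$ is disjoint from every $E \in \sE$.
\item The map $C \to Y$ is nonconstant, and $\phi$ contracts its image.
\item $K_Y \cdot C \le 0$.
\end{enumerate}
\end{setting}

Set $\rho \coloneqq \pi \circ \mu$. This morphism is separable and generically finite, and $H \cdot C>0$. For $E \in \sE$, define
\[
    A(E) \coloneqq 1 + \ord_E K_{Y/\PP^n}, \qquad \beta(E) \coloneqq \frac{E \cdot C}{H \cdot C} \ge 0.
\]
For $s \in Q_m$, let $v_E(s)$ be the order of vanishing of the section $\mu^*s$ along $E$. For a nonzero subspace $V \subset Q_m$, let $v_E(V)$ be the minimum of $v_E$ on $V$.

\begin{definition}
The \emph{defect} of a nonzero subspace $V \subset Q_m$ is
\[
    \epsilon(V) \coloneqq m - \sum_{E \in \sE} \beta(E)\, v_E(V).
\]
\end{definition}

\begin{lemma}\label{lem:defect}
In Setting \ref{set:curves}, the following hold.
\begin{enumerate}
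\item $\sum_{E \in \sE} \beta(E)A(E) \le b$.
\item $0 \le \epsilon(V) \le m$ for every nonzero subspace $V \subset Q_m$.
\item If $V$ is spanned by nonzero elements $s_0,\dots,s_N$ with no common factor, and all $s_i/s_0$ lie in $k(S)$, then $\epsilon(V)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $k_E \coloneqq \ord_E K_{Y/X}$. Lemma \ref{lem:canonical} gives
\[
    A(E) = 1 + k_E + (\delta-1)\ord_E \mu^*R \le 2\delta k_E.
\]
Moreover, $\sum k_E\, E \cdot C = K_Y \cdot C + rH \cdot C \le rH \cdot C$.

(2) and (3) For a nonzero $s_0 \in V$, the divisor $\divisor(\mu^*s_0) - \sum v_E(V)E$ is effective and has degree $\epsilon(V)\,H \cdot C$ on $C$. This gives (2), since the curves cover a dense subset of $Y$. In the situation of (3), the coefficient of this divisor along any prime divisor $G$ is $-\min_i \ord_G(s_i/s_0)$. So its support lies over a proper closed subset of $S$, and it misses a general $C$.
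\end{proof}

\subsection{Valued fields}\label{sub:valued}
A \emph{valued field} is an extension $F$ of $k$ with a non-archimedean absolute value that is trivial on $k$. For $z \in F^{n+1}$ and a subspace $W \subset P_m$, put
\[
    |z| \coloneqq \max_i |z_i|, \qquad |W(z)| \coloneqq \max_{g \in W}|g(z)|.
\]
We give $F(t)$ the Gauss absolute value, for which $|\sum c_jt^j| = \max_j |c_j|$.

Each $E \in \sE$ determines a point over a valued field, as follows. Let $\kappa$ be an algebraic closure of $k(E)$. Completion along $E$ embeds $k(Y)$ into $K_E \coloneqq \kappa((\tau))$, and we put $|\cdot| \coloneqq \exp(-\ord_\tau)$. Whenever $E$ is fixed, we number the variables so that $v_E(x_0)=0$, and we set
\[
    z_E \coloneqq (1,z_1,\dots,z_n) \in K_E^{n+1}, \qquad z_i \coloneqq x_i/x_0.
\]
Then $|z_E|=1$, and $|g(z_E)| = \exp(-v_E(g))$ for every form $g \in P$.

\section{Frobenius roots and divisorial valuations}
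This section constructs the ideals that approximate a linear system. It also shows that, near $z_E$, their size is computed by a bounded number of elements. We work in Setting \ref{set:curves}, and $q$ denotes a power of $p$.

\subsection{Frobenius roots}
Fix $E \in \sE$ and write $v \coloneqq \ord_E$. Let $\partial_i^{(j)}$ be the $j$th Hasse derivative on $k(z_1,\dots,z_n)$ with respect to $z_i$. The next lemma is the usual link between Frobenius and discrepancies (cf.~\cite{HW02}).

\begin{lemma}\label{lem:cartier}
Let $\partial \coloneqq \partial_1^{(q-1)} \dotsm \partial_n^{(q-1)}$. Then $v(\partial h) \ge v(h) - qA(E)$ for every $h \in k(z_1,\dots,z_n)$.
\end{lemma}

\begin{proof}
For a rational $n$-form $\omega$ on $Y$, put $\tilde v(\omega) \coloneqq 1 + \ord_E\omega$. Let $\operatorname{Tr}$ be the iterated Cartier operator attached to $q$. It is $q^{-1}$-linear, and it preserves both the forms that are regular along $E$ and those with at most a simple pole. Hence $\tilde v(\operatorname{Tr}\omega) \ge \tilde v(\omega)/q$.

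Since $\rho$ is separable, $dz \coloneqq dz_1 \wedge \dots \wedge dz_n$ satisfies $\tilde v(dz) = A(E)$ and $\operatorname{Tr}(h\,dz) = (\partial h)^{1/q}\,dz$. Therefore $v(\partial h) + qA(E) \ge v(h) + A(E)$.
\end{proof}

\begin{definition}[cf.~{\cite[Sections 2 and 3]{BMS08}}]\label{def:roots}
Let $V \subset P_m$ be a nonzero subspace and let $q>m$. Every form $G \in P$ can be written uniquely as
\[
    G = \sum_{0 \le \alpha_0,\dots,\alpha_n<q} g_\alpha^q\, x^\alpha,
\]
where each $g_\alpha$ is a form of degree at most $(\deg G)/q$. For $i \ge 0$, let $\mathfrak{a}_i$ be the ideal generated by the $g_\alpha$ for all $G \in V^{2^i}$. It is the smallest ideal with $V^{2^i} \subset \mathfrak{a}_i^{[q]}$, and it is generated in degrees at most $m_i \coloneqq \lfloor 2^im/q \rfloor$. Define $W_i \coloneqq \mathfrak{a}_i \cap P_{m_i}$.
\end{definition}

\begin{lemma}\label{lem:roots}
The spaces $W_i$ have the following properties.
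\begin{enumerate}
\item $W_0 = k$, and $W_{i+1} \subset W_i \cdot W_i \cdot P_j$ with $j = m_{i+1}-2m_i \in \{0,1\}$.
\item $|V(z)|^{2^i} \le |W_i(z)|^q$ for every point $z$ over a valued field with $|z|=1$.
\item $q\,v_E(W_i) \ge 2^i v_E(V) - qA(E)$ for every $E \in \sE$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $m_0=0$, and $V^{2^{i+1}} \subset (\mathfrak{a}_i^2)^{[q]}$ implies $\mathfrak{a}_{i+1} \subset \mathfrak{a}_i^2$. This proves (1).

If $|z|=1$, then every generator $g_\alpha$ of $\mathfrak{a}_i$ satisfies $|g_\alpha(z)| \le |W_i(z)|$, as we see by multiplying it by a power of a suitable variable. Expanding $G^{2^i}$ for $G \in V$ gives (2).

For (3), let $G \in V^{2^i}$ and put $x_0=1$. Among the $\alpha$ with $g_\alpha \ne 0$, homogeneity determines $\alpha_0$ from $\alpha_1,\dots,\alpha_n$. Hence
\[
    g_\alpha(z_E)^q = \partial\bigl(z_1^{q-1-\alpha_1} \dotsm z_n^{q-1-\alpha_n}\, G(z_E)\bigr),
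\]
and Lemma \ref{lem:cartier} applies.
\end{proof}

\subsection{Generators near a valuation}
We keep $E$ and $v$, and we set $w \coloneqq A(E)/D$. For $J \subset \{1,\dots,n\}$, write $k[z_J]$ and $k(z_J)$ for the ring and the field generated by the $z_i$ with $i \in J$.

\begin{lemma}\label{lem:radius}
There is a subset $J$ with more than $n-D$ elements such that
\[
    v(\partial_i^{(j)}h) \ge v(h) - jw
\]
for all $h \in k[z_J]$, $i \in J$ and $j \ge 0$.
\end{lemma}

\begin{proof}
For an operator $\theta$ on $k(z_J)$, let $\ell_J(\theta)$ be the supremum of $v(h)-v(\theta h)$ over all $h \in k(z_J)$ with $\theta h \ne 0$. Fix $q$ and put $\partial_J \coloneqq \prod_{i \in J}\partial_i^{(q-1)}$. Testing on $\prod_{i \in J}z_i^{q-1}$ shows that $\ell_J(\partial_J) \ge 0$. For $i \in J$ and $J' \coloneqq J \setminus \{i\}$, we claim that
\begin{equation}\label{eq:loss}
    \ell_J(\partial_J) \ge \ell_J(\partial_i^{(q-1)}) + \ell_{J'}(\partial_{J'}).
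\end{equation}
Indeed, $\partial_i^{(q-1)}$ is linear over the field $k(z_{J'})(z_i^q)$ and takes values in it. So $\ell_J(\partial_i^{(q-1)})$ can be computed on elements $h$ with $\partial_i^{(q-1)}h=1$. For such an $h$ and any $h' \in k(z_{J'})$, we have $\partial_J(hh') = \partial_{J'}h'$, and \eqref{eq:loss} follows.

Start with $J = \{1,\dots,n\}$, for which $\ell_J(\partial_J) \le qA(E)$ by Lemma \ref{lem:cartier}. As long as some $i \in J$ has $\ell_J(\partial_i^{(q-1)})>qw$, remove it. By \eqref{eq:loss}, this stops after fewer than $D$ steps. Choose a set $J$ that arises in this way for infinitely many $q$. Since $v(z_i) \ge 0$ and
\[
    \partial_i^{(j-1)}h = \partial_i^{(j)}(z_ih) - z_i\partial_i^{(j)}h,
\]
we obtain $\ell_J(\partial_i^{(j)}) \le qw$ for these $q$, all $i \in J$ and all $j<q$.

Suppose that the assertion fails for some $h$ and $i$. Let $j$ be the least index minimizing $v(\partial_i^{(j)}h)+jw$. Then $j \ge 1$, and $v(h)-v(\partial_i^{(j)}h) = jw+\eta$ with $\eta>0$. By the Leibniz rule and the choice of $j$, we have $v(\partial_i^{(Nj)}h^N) = Nv(\partial_i^{(j)}h)$ for all $N \ge 1$. Taking $N = \lfloor (q-1)/j \rfloor$ gives
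\[
    qw \ge N(jw+\eta) \ge (q-j)w + N\eta,
\]
which is false for large $q$.
\end{proof}

The next statement is a form of the existence of reductions of ideals \cite{NR54}.

\begin{proposition}\label{prop:generators}
Let $W \subset P_m$ be a nonzero subspace and let $E \in \sE$. There are $g_1,\dots,g_D \in W$ such that
\[
    |W(z')| = \max_j |g_j(z')|
\]
for every valued extension $F$ of $K_E$ and every $z' \in F^{n+1}$ with $|z'-z_E|<\exp(-w)$.
\end{proposition}

\begin{proof}
Take $J$ as in Lemma \ref{lem:radius}, and let $O$ be the valuation ring of $v$ in $k(z_J)$. It is a discrete valuation ring or a field. After putting $x_0=1$, a basis of $W$ defines a rational map
\[
    \Aff^{n-|J|}_{k(z_J)} \dashrightarrow \PP^N_{k(z_J)}.
\]
Let $Z \subset \PP^N_O$ be the closure of its image. The closed fiber of $Z$ has dimension less than $D$. As $k$ is infinite, there are $D$ linear forms with coefficients in $k$ that have no common zero on it. Let $g_1,\dots,g_D \in W$ be the corresponding elements.

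Given $z'$, we may divide it by $z'_0$ and assume $z'_0=1$. Taylor's formula and Lemma \ref{lem:radius} give $|h(z')-h(z_E)|<|h(z_E)|$ for every nonzero $h \in k[z_J]$. Hence evaluation at $z'$ is an isometric embedding $k(z_J) \to F$. Through this embedding, $z'$ is an $F$-point of the affine space above. If $|W(z')| \ne 0$, its image is an $F$-point of $Z$, whose reduction lies in the closed fiber. One of the $D$ linear forms is nonzero there, which is the assertion.
\end{proof}

\section{Bend and break}
In this section, we show that a linear system of small defect has small degree on many lines. We remain in Setting \ref{set:curves}.

Write $J_M(Z)$ for the scheme of $M$-jets of a smooth variety $Z$. The following lemma is one half of the codimension formula for contact loci (see \cite{ELM04,Zhu17}).

\begin{lemma}\label{lem:jets}
Suppose that $C$ is not mapped into any $E \in \sE$. Let $c \in C$ be a point mapping into some $E \in \sE$, and let $e_E$ be the multiplicity of $E|_C$ at $c$. For every $M$, there is an irreducible closed subset $Z \subset J_M(\PP^n)$ with the following properties.
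\begin{enumerate}
\item $Z$ contains the $M$-jet of $C \to \PP^n$ at $c$.
\item $Z$ has codimension at most $\sum_E e_EA(E)$.
\item Every form $G$ vanishes to order at least $\min\{M+1,\sum_E e_Ev_E(G)\}$ on every jet in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha \in J_M(Y)$ be the jet of $C \to Y$ at $c$. The jets having contact order at least $e_E$ with each $E$ are defined near $\alpha$ by at most $\sum e_E$ equations. Take an irreducible component of this locus through $\alpha$, and let $Z$ be the closure of its image. Then (1) and (3) hold.

The tangent space at $\alpha$ to the fiber of $J_M(Y) \to J_M(\PP^n)$ is the kernel of the Jacobian matrix of $\rho$ acting on $(k[t]/t^{M+1})^n$. Its dimension is at most the order of the Jacobian determinant along $C$ at $c$. By Setting \ref{set:curves} (1), this order is $\sum e_E(A(E)-1)$. This proves (2).
\end{proof}

\begin{proposition}\label{prop:lines}
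Let $U \subset P_m$ be a nonzero subspace. For every field $K \supset k$ and every $z \in K^{n+1}$, the closed set
\[
    \sL(U,z) \coloneqq \{[\xi] \in \PP^n_K \mid \deg_t G(z+t\xi) \le 3\epsilon(U) \text{ for all } G \in U\}
\]
has dimension at least $n-3b$.
\end{proposition}

\begin{proof}
By semicontinuity of the fiber dimension, we may assume $K=k$. Let $\Lambda \subset k^{n+1}$ be a subspace of dimension $3b+1$. The points $z$ such that $\sL(U,z)$ meets $\PP(\Lambda)$ form a closed cone $\Sigma \subset \Aff^{n+1}$. It suffices to show that $\Sigma = \Aff^{n+1}$.

Suppose not. Choose $C$ general, so that it is not mapped into $\PP(\Sigma)$, the base locus of $U$, or any $E \in \sE$. Composing $C \to Y$ with a power of Frobenius changes neither the genus $g$ of $C$ nor the numbers $\beta(E)$. So we may assume that $e \coloneqq H \cdot C$ is as large as we wish. The map $C \to \PP^n$ is given by some $\gamma \in H^0(C,L)^{n+1}$, where $L$ is a line bundle of degree $e$.

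Put $e' \coloneqq \lfloor e/3 \rfloor$. Choose distinct points $c_1,\dots,c_{e-e'} \in C$ whose images avoid the three loci above, and set
\[
    N \coloneqq \Lambda \otimes H^0\Bigl(C, L\bigl(-\textstyle\sum_j c_j\bigr)\Bigr), \qquad
    L' \coloneqq L^m\bigl(-\textstyle\sum_E v_E(U)\,E|_C\bigr).
\]
Then $\deg L' = e\,\epsilon(U)$, and $\dim N \ge (3b+1)(e'+1-g)>be$ for large $e$.

We first bend. Apply Lemma \ref{lem:jets}, with $M$ large, at each point of $C$ that maps into $\bigcup_E E$. Pull the resulting sets back to $J_M(\Aff^{n+1} \setminus \{0\})$, and take their closures in the affine space $J_M(\Aff^{n+1})$. By Lemma \ref{lem:defect} (1), their codimensions add up to at most $be$. Consider the set of $\nu \in N$ for which the jets of $\gamma+\nu$, taken in local trivializations of $L$, lie in these closures. It contains $0$, so it has positive dimension. A branch at infinity of a curve in this set gives
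\[
    \nu = \tau^{-h}(\xi+O(\tau)) \in N \otimes k((\tau)), \qquad h \ge 1, \quad 0 \ne \xi \in N,
\]
such that $G(\gamma+\nu) \in H^0(C,L') \otimes k((\tau))$ for every $G \in U$.

We now break. Call $j$ \emph{good} if $\xi$ does not vanish at $c_j$ as a section of $\Lambda \otimes L(-\sum c_j)$. There are at least $e-2e' \ge e/3$ good indices. For a good $j$, trivialize $L$ near $c_j$ and let $u$ be a local parameter. The substitution $u = \tau^ht$ gives
\begin{equation}\label{eq:bubble}
    \gamma+\nu = \gamma(c_j) + t\xi_j + O(\tau), \qquad 0 \ne \xi_j \in \Lambda.
\end{equation}
Since $\gamma(c_j) \notin \Sigma$, a general $G \in U$ satisfies
\[
    d_j \coloneqq \deg_t G(\gamma(c_j)+t\xi_j) > 3\epsilon(U)
\]
for all good $j$. Write $G(\gamma+\nu) = \tau^{-h'}(\theta+O(\tau))$ with $0 \ne \theta \in H^0(C,L')$.

We claim that $\theta$ vanishes to order at least $d_j$ at $c_j$. Expand $G(\gamma+\nu) = \sum_i a_i(\tau)u^i$. We have $\ord_\tau a_i \ge -h'$, with equality for $i = \ord_{c_j}\theta$. By \eqref{eq:bubble}, we also have $\ord_\tau a_i \ge -hi$, with equality for $i=d_j$. Hence $hd_j \le h' \le h\ord_{c_j}\theta$, as claimed.

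Thus $\theta$ has more than $(e/3) \cdot 3\epsilon(U) = \deg L'$ zeros, a contradiction.
\end{proof}

\section{Subvarieties of small degree}
The purpose of this section is to show that the cover does not split over subvarieties of small codimension defined by equations of small degree, even after reduction. Let $\kappa \supset k$ be an algebraically closed field, and regard $B$ as a hypersurface in $\PP^n_\kappa$.

\begin{lemma}\label{lem:transverse}
Let $c \ge 1$ and $\Delta \ge 1$ satisfy $n \ge 2c+2$ and $d>c\Delta^2$. Let $Z \subset \PP^n_\kappa$ be a subvariety of codimension at most $c$ and degree at most $\Delta$. Then $Z \not\subset B$, and at a general point of every component of $Z \cap B$, the variety $Z$ is smooth and transverse to $B$.
\end{lemma}

\begin{proof}
Let $W \subset \PP^n_\kappa$ be any subvariety of codimension $c' \ge 1$ and degree less than $d$. We first show that the locus
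\[
    \{x \in W_{\mathrm{reg}} \cap B \mid T_xW \subset T_xB\}
\]
has dimension less than $c'$. Near a smooth point, $W$ is cut out by forms $q_1,\dots,q_{c'}$ of degree $\deg W$ with independent differentials, namely by the equations of general cones over $W$ (see \cite[Proof of Theorem 1]{Mum70}). Along the locus, $df$ is a nonzero linear combination of the $dq_i$, and the coefficients define a map to $\PP^{c'-1}$. Suppose that this map contracts a curve, with closure $\Gamma \subset B$. Then some constant linear combination $q_0$ of the $q_i$ satisfies $dq_0 = \psi\,df$ along $\Gamma$, with $\psi \ne 0$. Since $df$ vanishes nowhere on $B$, the factor $\psi$ is a regular section of $\sO_\Gamma(\deg W-d)$. This is impossible, and the bound follows.

In particular, $B$ contains no subvariety of degree less than $d$ and of codimension at most $c+1$ in $\PP^n$. So $Z \not\subset B$. The singular locus of $Z$ lies in the zero set of a maximal minor of the Jacobian matrix of such cones over $Z$. Thus its components of codimension one in $Z$ have degree at most $c\Delta^2$, and none of them lies in $B$. Every component of $Z \cap B$ therefore meets $Z_{\mathrm{reg}}$. It has dimension at least $n-c-1>c$, so it is not contained in the locus of tangency.
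\end{proof}

\begin{definition}\label{def:general}
A line in $\PP^n$ is \emph{split} if the restriction of $f$ to it is an $\ell$th power, possibly zero, for some prime $\ell \mid \delta$. In case (b) of Theorem \ref{main:fib}, we require that the split lines form a subset of codimension at least $d/2$ in the Grassmannian.
\end{definition}

The $\ell$th powers form a closed subset of codimension $d-d/\ell \ge d/2$ in the space of binary forms of degree $d$. A dimension count on the incidence variety shows that the requirement holds on a dense open set of hypersurfaces.

\begin{proposition}\label{prop:nonsplit}
Let $K_0 \coloneqq \kappa((\tau))$. Let $\sL \subset \PP^n_{K_0}$ be a closed set of dimension at least $n-2D^2$ that is cut out by forms of degree at most $2D+1$. Then there are a valued extension $F$ of $K_0$ and a vector $\xi \in F^{n+1}$ with $|\xi|=1$ and $[\xi] \in \sL(F)$, such that the residue class of $f(\xi)$ is not an $\ell$th power in the residue field of $F$ for any prime $\ell \mid \delta$.
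\end{proposition}

\begin{proof}
Put $c \coloneqq 2D^2$, $D' \coloneqq 2D+1$ and $\Delta \coloneqq (D')^c$. Let $K$ be an algebraic closure of $K_0$, and let $Z$ be a component of $\sL_K$ of codimension $c' \le c$. Then $Z$ is also a component of the intersection of $c'$ general forms of degree $D'$ vanishing on $\sL_K$. In particular, $\deg Z \le \Delta$. Every subvariety of $\PP^n_K$ is defined over a finite extension of $K_0$, so it has a specialization in $\PP^n_\kappa$. This is an effective cycle of the same dimension and degree, and specialization commutes with proper intersections (see \cite[Section 20.3]{Ful98}).

Suppose first that (a) holds. Then $d>c\Delta^2$, so Lemma \ref{lem:transverse} applies to any component $\bar Z$ of the specialization of $Z$. Cut with a general linear subspace of codimension $\dim Z-1$ defined over $\kappa$. We obtain a curve $\Gamma \subset Z$ of degree at most $\Delta$, whose specialization contains a component $\bar\Gamma$ of a general curve section of $\bar Z$. By Bertini's theorem, $\bar\Gamma$ meets $B$ transversally at smooth points, and there are at least $d$ of them. Choose a variable $x_i$ that is not identically zero on $\bar\Gamma$.

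By semistable reduction \cite[Section 2]{Liu06}, over a finite extension $K_1$ of $K_0$, the normalization of $\Gamma$ has a semistable model that dominates the closure of $\Gamma$ in projective space. Let $\Gamma'$ be a component of its closed fiber mapping onto $\bar\Gamma$. The geometric genus of $\Gamma'$ is at most that of $\Gamma$, hence at most $(\Delta-1)(\Delta-2)/2$. Give $F \coloneqq K_1(\Gamma)$ the absolute value defined by $\Gamma'$, and let $\xi \coloneqq (x_j/x_i)_j$. Then $|\xi|=1$, the residue field is $\kappa(\Gamma')$, and the residue class of $f(\xi)$ is $(f/x_i^d)|_{\bar\Gamma}$.

If this class were an $\ell$th power, then $\Gamma'$ would dominate a tame cyclic cover of degree $\ell$ of the normalization of $\bar\Gamma$, branched at $d$ or more points. By the Hurwitz formula, the genus of $\Gamma'$ would be at least $(d-2)/2$. This contradicts $d>\Delta^2$.

Suppose next that (b) holds. Take a point of $Z$ that lies on no other component of the intersection of the $c'$ forms. The lines through it in that intersection are defined by $c'D'$ equations in $\PP^{n-1}$, and they all lie in $Z$. Hence the lines in $Z$ form a subset of the Grassmannian of codimension at most
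\[
    c(D'+1) = 4D^3+4D^2 < d/2.
\]
The specialization of this subset has the same dimension. So there is a line $\Gamma \subset Z$ whose specialization $\bar\Gamma$ is not split. We take $F = K_1(\Gamma)$ for a finite extension $K_1$ of $K_0$ over which $\Gamma$ is defined, with the absolute value defined by $\bar\Gamma$, and we define $\xi$ as before.
\end{proof}

\section{Descent of fibrations}\label{sec:descent}
We first prove Theorem \ref{main:key}, and then deduce Theorem \ref{main:fib}.

\begin{theorem}[Theorem \ref{main:key}]\label{thm:key}
In Setting \ref{set:curves}, let $V \subset P_m$ be a nonzero subspace. Let $q>m$ be a power of $p$, let $I \ge 0$, and suppose that $\lambda \coloneqq 2^I/q$ satisfies $\lambda\epsilon(V) \le 4\delta b$. Let $s = \sum_{i=0}^{\delta-1}h_iy^i$ be a homogeneous element of $Q$ with $h_i \in P$ and $\Nm(s) \in V$. Then
\[
    \delta\,v_E(h_i) \ge v_E(V) - \frac{2A(E)}{\lambda}
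\]
for all $i$ and all $E \in \sE$.
\end{theorem}

\begin{proof}
Fix $E$, and write $z \coloneqq z_E$ and $A \coloneqq A(E)$. Let $W_0,\dots,W_I$ be as in Definition \ref{def:roots}, and set
\[
    \sL' \coloneqq \{[\xi] \in \PP^n_{K_E} \mid \deg_t g(z+t\xi) \le D \text{ for all } i \le I \text{ and } g \in W_i\}.
\]

\emph{Step 1: $\dim\sL' \ge n-3b$.}
Let $U \subset P_{2^Im}$ be spanned by the products
\[
    g^q\,G^{2^I-2^i}\,h, \qquad 0 \le i \le I, \quad g \in W_i, \quad G \in V, \quad h \in P_{2^im-qm_i}.
\]
By Lemma \ref{lem:roots} (3), we have $v_{E'}(U) \ge 2^Iv_{E'}(V)-qA(E')$ for every $E' \in \sE$. Lemma \ref{lem:defect} (1) then gives
\[
    3\epsilon(U) \le 3q(\lambda\epsilon(V)+b) \le qD.
\]
No nonzero form in $P$ vanishes at $z$. So the degree in $t$ of such a product at $z+t\xi$ is at least $q\deg_t g(z+t\xi)$. Hence $\sL(U,z) \subset \sL'$, and Proposition \ref{prop:lines} applies.

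\emph{Step 2: $\sL'$ is cut out by forms of degree at most $2D+1$.}
The coefficient of $t^j$ in $g(z+t\xi)$ is a form of degree $j$ in $\xi$. Suppose that these coefficients vanish at $\xi$ for $D<j \le 2D+1$, for all $i \le I$ and all $g \in W_i$. The elements of $W_0$ have degree zero in $t$. If those of $W_i$ have degree at most $D$, then those of $W_{i+1}$ have degree at most $2D+1$ by Lemma \ref{lem:roots} (1), and hence at most $D$. By induction, $[\xi] \in \sL'$.

\emph{Step 3: sliding the valuation.}
Let $g_1,\dots,g_D \in W_I$ be given by Proposition \ref{prop:generators}. Let $\sL \subset \sL'$ be the set on which all $g_j(z+t\xi)$ are independent of $t$. It is defined in $\sL'$ by $D^2$ forms of degree at most $D$. Since $3b+D^2 \le 2D^2$, Proposition \ref{prop:nonsplit} provides a field $F$ and a vector $\xi \in F^{n+1}$ with $|\xi|=1$ and $[\xi] \in \sL(F)$.

For every $t_0$ in an algebraic closure of $F$ with $|t_0|<\exp(-A/D)$, we have
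\[
    |W_I(z+t_0\xi)| = \max_j|g_j(z+t_0\xi)| = \max_j|g_j(z)| = |W_I(z)|.
\]
For $g \in W_I$, Cauchy's estimate thus bounds the coefficient of $t^j$ in $g(z+t\xi)$ by $\exp(jA/D)\,|W_I(z)|$. Only $j \le D$ occurs. Therefore the point $z' \coloneqq z+t\xi \in F(t)^{n+1}$ satisfies $|W_I(z')| \le \exp(A)\,|W_I(z)|$. As $|z'|=1$, Lemma \ref{lem:roots} (2) and (3) yield
\begin{equation}\label{eq:slide}
    |V(z')|^\lambda \le |W_I(z')| \le \exp(A)\,|W_I(z)| \le \exp(2A)\,|V(z)|^\lambda.
\end{equation}

\emph{Step 4: the norm at $z'$.}
Let $\tilde F$ be the residue field of $F$. The reduction $\tilde f \in \tilde F[t]$ of $f(z')$ has the residue class of $f(\xi)$ as its leading coefficient. So $\tilde f$ is not an $\ell$th power in $\tilde F(t)$ for any prime $\ell \mid \delta$. By Kummer theory, $\tilde F(t)[y]/(y^\delta-\tilde f)$ is a field, and its nonzero elements have nonzero norm. It follows that $|\Nm(s)(z')| = \max_i|h_i(z')|^\delta$. Since $h_i(z)$ is the constant term of $h_i(z')$, we conclude from \eqref{eq:slide} that
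\[
    |h_i(z)|^\delta \le |\Nm(s)(z')| \le |V(z')| \le \exp(2A/\lambda)\,|V(z)|. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:descent}
In Setting \ref{set:curves}, we have $k(S) \subset k(\PP^n)$ and $\dim S<3b$.
\end{theorem}

\begin{proof}
Let $u \in k(S)$ be nonconstant, and write $u = s_0/s_1$ with coprime $s_0,s_1 \in Q_m$. Let $M$ be the span of $s_0$ and $s_1$, and let $V \subset P_{\delta m}$ be the span of the norms of the elements of $M$. Then $\epsilon(M)=0$ by Lemma \ref{lem:defect} (3). Considering a general element of $M$, we see that
\begin{equation}\label{eq:norm}
    v_E(V) = \sum_{j=0}^{\delta-1}v_E(\sigma^jM).
\end{equation}

We claim that $\epsilon(V)=0$. Fix a power $q>\delta m$ of $p$, so that $\epsilon(V)/q<1$. If $\epsilon(V)>0$, we can choose $\lambda = 2^I/q$ with
\[
    2\delta b<\lambda\epsilon(V) \le 4\delta b.
\]
The automorphism $\sigma^j$ multiplies each term $h_iy^i$ by a root of unity. So Theorem \ref{thm:key} gives $\delta\,v_E(\sigma^jM) \ge v_E(V)-2A(E)/\lambda$ for all $j$. Inserting these inequalities for $j \ne 0$ into \eqref{eq:norm}, we get
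\[
    \delta\,v_E(M) \le v_E(V) + \frac{2(\delta-1)A(E)}{\lambda}.
\]
Multiply by $\beta(E)$ and sum over $E$. By Lemma \ref{lem:defect} (1), the result is
\[
    \delta m \le \delta m - \epsilon(V) + \frac{2(\delta-1)b}{\lambda}.
\]
This contradicts the choice of $\lambda$, and the claim follows.

Theorem \ref{thm:key} now applies with arbitrarily large $\lambda$. Hence every $s = \sum h_iy^i \in M$ satisfies $\delta\,v_E(h_i) \ge v_E(V)$ for all $i$ and $E$. If $h_i \ne 0$, then $\deg h_i = m-ia$, and Lemma \ref{lem:defect} (2) gives
\[
    0 \le \delta\,\epsilon(kh_i) \le \epsilon(V)-\delta ia = -\delta ia.
\]
So $h_i=0$ for $i \ge 1$. Thus $s_0,s_1 \in P$, and $u \in k(\PP^n)$.

It remains to bound $\dim S$, which we may assume to be positive. Choose forms $G_0,\dots,G_N \in P$ of the same degree and with no common factor, such that the $G_i/G_0$ generate $k(S)$. Their span $U$ has defect zero. By Proposition \ref{prop:lines}, the morphism
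\[
    (G_0,\dots,G_N) \colon \Aff^{n+1} \to \Aff^{N+1}
\]
is constant on a subvariety of codimension at most $3b$ through each point. So its image has dimension at most $3b$. The closure of the image is a cone of dimension $\dim S+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:fib}]
After shrinking $S$ and replacing $L$ with a multiple, we may assume that $L$ embeds $Y$ into $\PP^N_S$. Since $Y$ is normal, there is a smooth open set $Y^\circ \subset Y$, with complement of codimension at least two, on which $Y \dashrightarrow X$ is a morphism. Removing a further closed set of codimension at least two, we arrange that $Y^\circ$ satisfies Setting \ref{set:curves} (1).

Consider the variety of tuples consisting of a point of $Y$ and $l-1$ hyperplanes through it. It is irreducible and dominates $Y$. Its generic fiber over $S \times (\check\PP^N)^{l-1}$ is a projective curve that maps into $Y^\circ$, and $K_Y$ has nonpositive degree on it. The geometric components of this curve are conjugate, so the same holds for each of them. Spreading out the normalization of one component gives a family $\sC \to T$ as in Setting \ref{set:curves}. Now apply Theorem \ref{thm:descent}, noting that $3b = 6\delta r$.
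\end{proof}

\section{Irrationality and birational automorphisms}
In this section, we derive Theorem \ref{main:bir} and give explicit examples.

\begin{theorem}[Theorem \ref{main:bir}]\label{thm:bir}
The variety $X$ is neither ruled nor birational to a conic bundle, and $\Bir(X) = \Aut(X)$.
\end{theorem}

\begin{proof}
A ruling or a conic bundle has a base of dimension $n-1 \ge 6\delta r$, which Theorem \ref{main:fib} excludes.

Let $\psi \in \Bir(X)$. For general linear forms $\ell_0$ and $\ell_1$, the blowup of $X$ along $\{\ell_0=\ell_1=0\}$ is smooth and maps to $\PP^1$. Its canonical class restricts to $(1-r)H$ on the generic fiber. We identify this blowup birationally with $X$ through $\psi$. Then Theorem \ref{main:fib} gives $\psi^*(\ell_0/\ell_1) \in k(\PP^n)$. These ratios generate $k(\PP^n)$, and the same argument applies to $\psi^{-1}$. Hence $\psi$ lies over a birational automorphism $\bar\psi$ of $\PP^n$.

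Since $d \ge n+2$, the hypersurface $B$ carries a nonzero regular form of top degree, so it is not ruled. An exceptional divisor over a smooth variety is ruled by Abhyankar's lemma \cite[Theorem VI.1.2]{Kol96}. Thus $\bar\psi$ maps $B$ birationally to a divisor. The cover $\pi$ is branched along this divisor, so it is $B$ again.

By Lemma \ref{lem:canonical}, a section of $\omega_{\PP^n}(B)$ is regular along every divisor over $\PP^n$ other than $B$. It follows that $\bar\psi^*$ preserves $H^0(\PP^n,\omega_{\PP^n}(B))$. The line bundle $\omega_{\PP^n}(B)$ is very ample, so $\bar\psi$ is an automorphism. As $X$ is the normalization of $\PP^n$ in $k(X)$, so is $\psi$.
\end{proof}

\begin{corollary}\label{cor:fermat}
For every prime $p$ and every $r \ge 1$, there are smooth Fano varieties over $\FF_p$ of arbitrarily large dimension which, over $\overline{\FF}_p$, have Picard number one and index $r$, and are unirational but not ruled.
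\end{corollary}

\begin{proof}
Take $\delta=2$ if $p$ is odd, and $\delta=3$ if $p=2$. Let $q$ be a large power of $p$ with odd exponent, so that $a \coloneqq (q+1)/\delta$ is an integer. Put $n \coloneqq (\delta-1)a+r-1$, and let $X$ be given by
\[
    y^\delta = x_0^{q+1} + \dots + x_n^{q+1}.
\]
By case (a) of Theorem \ref{thm:bir}, $X$ is not ruled over $\overline{\FF}_p$. The substitution $y = x_{n+1}^a$ shows that $X$ is dominated by an $n$-dimensional Fermat hypersurface of degree $q+1$. Such a hypersurface is unirational over $\overline{\FF}_p$ when $n \ge 2$ (see \cite{Shi92}).
\end{proof}

\end{document}
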